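\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.0cm]{geometry}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\title[Interacting vortex helices and rings with swirl]{Interacting vortex helices and vortex rings with swirl for the incompressible Euler equations in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

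\begin{document}
\begin{abstract}
We study the motion of thin vortex tubes in Euler flows with helical or axial symmetry, and remove the no-swirl assumption on which the known results rest. For any number of filaments, with circulations of either sign and strong axial flow in their cores, we construct smooth solutions in $\R^3$ whose cross-sectional vorticity stays in discs of radius $O(\ve)$. Unless they nearly collide or leave a prescribed region, the cores obey an explicit Hamiltonian system, with error $O(\ve^{9/10})$, for a time which is a negative power of $\ve$. This proves the existence form of the vortex filament conjecture for interacting helices and rings with swirl, with the swirl-dependent coefficient predicted by formal asymptotics. It also gives leapfrogging rings with swirl. For rings with distinct radii and speeds we obtain classical solutions for all positive times.
\end{abstract}
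\maketitle

\section{Introduction}
The velocity $\mathbf u$ and the vorticity $\vec\omega$ of an ideal incompressible fluid filling the whole space satisfy
\begin{equation}\label{euler}
\vec\omega_t+(\mathbf u\cdot\nabla)\vec\omega=(\vec\omega\cdot\nabla)\mathbf u,\qquad \vec\omega=\nabla\times\mathbf u,\qquad \nabla\cdot\mathbf u=0\qquad\text{in }\R^3\times(0,T).
\end{equation}
We are interested in solutions whose vorticity occupies tubes of small radius $\ve$. A formal computation going back to Da Rios \cite{DR} predicts that the axis of a tube with circulation $\Gamma$, curvature $\kappa$ and binormal $\mathbf B$ moves by
\begin{equation}\label{binormal}
\pa_\tau\gamma=c\,\kappa\mathbf B,\qquad \tau=|\log\ve|\,t,
\end{equation}
with $c=\Gamma/4\pi$. The \emph{vortex filament conjecture} asks for true solutions of \eqref{euler} which behave in this way. For general curves we refer to the conditional result of Jerrard and Seis \cite{JS}, and to \cite{dPJMW} for the Gross--Pitaevskii analogue.

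Much more is known for circles and helices. Rigidly moving solutions were constructed in \cite{Fr} for rings and in \cite{DdPMW1,GM} for helices. Averkiou and Musso \cite{AM} obtained helices in $\R^3$ with compactly supported cross-sections, and clusters of these appear in \cite{AMY}. The evolution of a single filament is studied in \cite{BCM,GJZ,GZ}, and that of several helices in \cite{DLM,CFQW}. Leapfrogging rings were constructed in \cite{DdPMW2,DHLM} on bounded intervals of $\tau$, and in \cite{GHH} as time-periodic patches.

All these results on circles and helices assume that the flow has \emph{no swirl}, meaning that the velocity is orthogonal to the orbits of the symmetry. Vortex stretching then disappears from the reduced equations. A scalar vorticity is transported, solutions are global \cite{UY,ET}, and the sign and the $L^p$ norms of the vorticity are conserved. Real vortex tubes usually carry a flow along their axis, and Saffman \cite{Sa} and Moore and Saffman \cite{MS} found formally that this flow changes the law of motion. With swirl, none of the above tools is available, and finite-time singularities have recently been reported in the axisymmetric class \cite{Bl1,Bl2}. To our knowledge, the only thin Euler vortices with swirl constructed so far move rigidly, such as the rings of Turkington \cite{Tu} and the helices of Qin and Wan \cite{QW}. The purpose of this paper is to construct solutions with genuine dynamics.

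\subsection{Setting of the problem}
Fix $h\ge0$ and let $\xi=(-x_2,x_1,h)$. We consider velocity fields invariant under the flow of $\xi$. They are helical if $h>0$ and axisymmetric if $h=0$, and their \emph{swirl} is $\eta=\mathbf u\cdot\xi$. We label the orbits of $\xi$ by the points of a planar domain $\Sigma$ through a projection $\boldsymbol\pi$, and we write $g=|\xi|^{-2}$.

For $h>0$ we take $\Sigma=\R^2$ and $\boldsymbol\pi(x',x_3)=R_{-x_3/h}x'$, where $R_\phi$ is the rotation by the angle $\phi$. For $x\in\Sigma$ we set
\[
g=\frac1{h^2+|x|^2},\qquad K=\mathrm{Id}-g\,x\otimes x,\qquad b=2h^2g^2 .
\]
For $h=0$ we take $\Sigma=\R\times(0,\infty)$, and the circle of height $z$ and radius $r$ has the label $x=(z,r^2/2)$. In this case
\[
g=r^{-2},\qquad K=\operatorname{diag}(r^{-2},1),\qquad b=0 .
\]
Let $\nabla^\perp=(\pa_2,-\pa_1)$ and $\{f_1,f_2\}=\nabla f_1\cdot\nabla^\perp f_2$. As we recall in Section \ref{red}, the invariant field with swirl $\eta$ and projection $D\boldsymbol\pi(\mathbf u)=\nabla^\perp\psi$ solves \eqref{euler} whenever
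\begin{equation}\label{sys}
\left\{\begin{aligned}
&\pa_t\eta+\{\eta,\psi\}=0,\\
&\pa_tw+\{w+b\eta,\psi\}+\eta\{\eta,g\}=0,\\
&-\nabla\cdot(K\nabla\psi)=w
\end{aligned}\right.\qquad\text{in }\Sigma\times(0,T).
\end{equation}
The functions $w$ and $\eta$ will have compact support in $\Sigma$, and $\vec\omega$ vanishes on all orbits outside these supports. We always take $\psi=\int G(\cdot,x')w(x')\,\dd x'$, where for $h>0$ and $h=0$ respectively
\begin{equation}\label{green}
\begin{aligned}
G(x,x')&=\frac1{4\pi h}\lim_{n\to\infty}\bigg[\int_{-2\pi n}^{2\pi n}\frac{(h^2+x\cdot R_\phi x')\,\dd\phi}{\sqrt{|x-R_\phi x'|^2+h^2\phi^2}}-2h\log n\bigg]-\frac{|x|^2+|x'|^2}{4\pi h^2},\\
G(x,x')&=\frac1{4\pi}\int_{-\pi}^{\pi}\frac{rr'\cos\phi\,\dd\phi}{\sqrt{(z-z')^2+r^2+r'^2-2rr'\cos\phi}} .
\end{aligned}
\end{equation}
We put $m=\sqrt{\det K}$ and $A=(K/m)^{1/2}$, so that $\det A=1$. The regular part of $G$ is
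\[
\mathcal R(p)=\lim_{x\to p}\Big[G(x,p)+\frac1{4\pi m(p)}\log\big(m(p)K(p)^{-1}(x-p)\cdot(x-p)\big)\Big].
\]

The $j$-th core, $1\le j\le N$, is described by a vorticity profile $W_j$ and a swirl profile $S_j$. We assume that
\begin{equation}\label{hyp}
W_j,S_j\in C_c^\infty(B_1)\text{ are radial and constant near }0,\qquad W_j\not\equiv0\text{ is monotone in }|y| .
\end{equation}
No sign, monotonicity or smallness is required of $S_j$. Define
\[
\Gamma_j=\int W_j,\qquad M_j=\int S_j^2,\qquad e_j=-\frac1{\Gamma_j^2}\iint W_j(y)W_j(y')\log|y-y'|\,\dd y\,\dd y' .
\]
For a swirl amplitude $\lambda>0$ and $P=(P_1,\dots,P_N)\in\Sigma^N$, the reduced Hamiltonian is
\begin{equation}\label{ham}
H(P)=\sum_{j}\Big[\frac{\Gamma_j^2\,(|\log\ve|+e_j)}{4\pi m(P_j)}+\frac{\Gamma_j^2}2\mathcal R(P_j)+\frac{\lambda^2M_j}2g(P_j)\Big]+\sum_{j<l}\Gamma_j\Gamma_lG(P_j,P_l).
\end{equation}
Finally, for $R>1$ let $\Sigma_R=\overline{B_R}$ if $h>0$, and $\Sigma_R=\R\times[1/R,R]$ if $h=0$. The admissible configurations are
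\[
\cP=\big\{P\in\Sigma_R^N:\ |P_j-P_l|\ge\ve^{a}\text{ for }j\ne l\big\},\qquad a=\frac1{100}.
\]

\subsection{Statement of the main results}

\begin{theorem}\label{thm1}
Let $h\ge0$, $R>1$, and let $W_j,S_j$ satisfy \eqref{hyp}. For every sufficiently small $\ve>0$, every $\lambda\in(0,\ve^{-a}]$ and every $P^0\in\cP$, there is a $C^\infty$ solution of \eqref{sys}, and hence of \eqref{euler}, on an interval $[0,T_\ve]$, of the form
\begin{equation}\label{form}
w=\frac1{\ve^2}\sum_{j=1}^Nw_j(y_j,t),\qquad \eta=\frac\lambda\ve\sum_{j=1}^N\eta_j(y_j,t),\qquad y_j=A(P_j(t))^{-1}\,\frac{x-P_j(t)}\ve .
\end{equation}
It has the following properties.
\begin{enumerate}
\item[(i)] The functions $w_j(\cdot,t)$ and $\eta_j(\cdot,t)$ are supported in $B_2$, and $\|w_j-W_j\|_{C^1}+\|\eta_j-S_j\|_{C^2}\le\ve^{9/10}$.
\item[(ii)] The centres satisfy $|P(0)-P^0|\le\ve$ and
\begin{equation}\label{law}
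\big|\Gamma_j\dot P_j-\nabla^\perp_{P_j}H(P)\big|\le\ve^{9/10}.
\end{equation}
\item[(iii)] Either $T_\ve=\ve^{-a}$, or $P(T_\ve)\notin\cP$.
\end{enumerate}
\end{theorem}

Here $t$ is the physical time, in which the binormal flow takes place on intervals of length $|\log\ve|^{-1}$. To describe the limit $\ve\to0$, we assume that
\begin{equation}\label{cj}
\frac{\lambda^2}{|\log\ve|}\to\lambda_0\in[0,\infty),\qquad\text{and set}\qquad c_j(p)=\frac{\Gamma_j}{4\pi}-\frac{\lambda_0M_j}{\Gamma_j}\,m(p)g(p).
\end{equation}

\begin{corollary}\label{cor}
Under \eqref{cj}, the solutions of Theorem \ref{thm1} satisfy the following.
\begin{enumerate}
\item[(i)] \emph{Binormal flow.} Let $P^0$ be fixed and label helices or circles of pairwise distinct radii. Let $\mathcal G_j(\tau)$ be their evolutions under \eqref{binormal} with $c=c_j(P^0_j)$, with unit tangents $\mathbf T$. Then $|\log\ve|\,T_\ve\to\infty$ and, for every $\tau\ge0$,
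\[
\vec\omega\big(\cdot,|\log\ve|^{-1}\tau\big)\rightharpoonup\sum_j\Gamma_j\,\delta_{\mathcal G_j(\tau)}\mathbf T_{\mathcal G_j(\tau)}\qquad\text{in the sense of distributions.}
\]
\item[(ii)] \emph{Nearly parallel filaments.} Let $h>0$, and let $\chi_j=e^{ix_3/h}\zeta_j(\tau)$, $0\le\tau\le T$, be any collision-free helical solution of the Klein--Majda--Damodaran system \cite{KMD}
\[
\pa_\tau\chi_j=ic_j(0)\,\pa_{x_3}^2\chi_j+\frac i{2\pi}\sum_{l\ne j}\Gamma_l\frac{\chi_j-\chi_l}{|\chi_j-\chi_l|^2}.
\]
If $P^0_j=|\log\ve|^{-1/2}\zeta_j(0)$, then $|\log\ve|^{1/2}P_j(|\log\ve|^{-1}\tau)\to\zeta_j(\tau)$ uniformly on $[0,T]$.
\item[(iii)] \emph{Leapfrogging.} Let $h=0$ and $\lambda=1$, and take two identical cores with positive circulation. Let $P_1^0,P^0_2=p_*\pm|\log\ve|^{-1/2}d_*$, with $p_*$ in the interior of $\Sigma_R$ and $d_*\neq0$. Then $T_\ve=\ve^{-a}$, the distance $|P_1-P_2|$ stays comparable to $|\log\ve|^{-1/2}$, and the rings pass through each other at least $c\,\ve^{-a}|\log\ve|$ times.
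\end{enumerate}
\end{corollary}

When the filaments move apart, the construction becomes global in time.

\begin{theorem}\label{thm2}
Let $h=0$ and assume \eqref{hyp} and \eqref{cj}. Fix points $P_j^0=(z_j,r_j^2/2)$ whose radii $r_j$ are pairwise distinct and whose speeds $c_j(P_j^0)/r_j$ are pairwise distinct. For all small $\ve$ there is a finite-energy solution of \eqref{euler} on $\R^3\times[0,\infty)$, with $\mathbf u(\cdot,t)\in C^{2}$, which has the form \eqref{form} and satisfies \emph{(i)} and \emph{(ii)} of Theorem \ref{thm1} for all $t\ge0$. The heights and radii of its rings satisfy
\[
\sup_{t\ge0}\Big(|r_j(t)-r_j|+\Big|\frac{\dot z_j(t)}{|\log\ve|}-\frac{c_j(P_j^0)}{r_j}\Big|\Big)\to0\qquad\text{as }\ve\to0 .
\]
As $t\to\infty$, the difference between $(w,\eta)$ and a sum of $N$ exact travelling rings tends to zero in $C^1\times C^2$.
\end{theorem}

The initial heights $z_j$ are arbitrary, so the rings may overtake one another before they separate. We add some comments.

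\begin{remark}
The velocity along the cores has size $\lambda/\ve$, while the velocity around them has size $1/\ve$. The swirl is therefore not a small perturbation. For one ring with core radius $\rho=\ve r^{-1/2}$, \eqref{law} reads
\[
\dot z=\frac\Gamma{4\pi r}\Big(\log\frac{8r}\rho-\frac12+e\Big)-\frac1{\Gamma r}\iint u_\theta^2\,\dd r\,\dd z+O(\ve^{9/10}),
\]
which is Saffman's formula \cite{Sa}. If $\lambda_0>0$, the coefficient $c_j$ may vanish or have the sign opposite to $\Gamma_j$.
\end{remark}

\begin{remark}
For $S_j=0$, Theorem \ref{thm1} is a time-dependent counterpart of \cite{AM,AMY}. No balancing condition is imposed on the points, and the cross-sections keep a diameter of order $\ve$ far beyond the time scale of \cite{DLM,DdPMW2,DHLM}.
\end{remark}

\begin{remark}
Like those of \cite{AM,DdPMW2}, our results are existence theorems. The data are prepared with exponential accuracy, and we make no claim about arbitrary concentrated data or about curves without symmetry. The exponents $1/100$ and $9/10$ are not optimal.
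\end{remark}

\subsection{Reduction of the problem}\label{red}
We first derive \eqref{sys}. Let $\alpha=\mathbf u^\flat$, $\beta=g\,\xi^\flat$ and $\mu=\boldsymbol\pi^*(\dd x_1\wedge\dd x_2)$. An invariant field is divergence-free exactly when its projection is. Direct computation gives $\dd\beta=b\mu$ and $\dd(\alpha-\eta\beta)=w\mu$. Hence
\begin{equation}\label{twoform}
\dd\alpha=q\,\mu+\dd\eta\wedge\beta,\qquad q=w+b\eta .
\end{equation}
Equation \eqref{euler} states that $(\pa_t+L_{\mathbf u})\dd\alpha=0$, where $L_{\mathbf u}$ is the Lie derivative. We have $L_{\mathbf u}\mu=0$ and $L_{\mathbf u}\beta=\dd(g\eta)+b\,\dd\psi$. So, if $\eta$ is transported, \eqref{euler} reduces to $\pa_tq+\{q,\psi\}+\eta\{\eta,g\}+b\{\eta,\psi\}=0$. This is the second line of \eqref{sys}.

Next we introduce the fast time $s=t/\ve^2$ and, near each core, the inner variable $y$ given by
\begin{equation}\label{frame}
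x=p_j(s)+\ve A_jy,\qquad A_j=A(p_j),\qquad \frac{\dd p_j}{\dd s}=\ve A_jv_j .
\end{equation}
As in \cite{AM}, the matrix $A_j$ makes the elliptic operator isotropic at $p_j$. Write $w=\ve^{-2}w_j(y,s)$ and $\eta=\lambda\ve^{-1}\eta_j(y,s)$ near $p_j$, and let $\psi_j,g_j,b_j$ be $\psi,g,b$ in the variable $y$. Since $\det A=1$, there is a quadratic polynomial $\ell_j$ with
\[
\nabla^\perp\ell_j=-v_j-\ve A_j^{-1}DA(p_j)[A_jv_j]\,y,\qquad \ell_j(0)=0 .
\]
With $D_j=\pa_s+\{\,\cdot\,,\psi_j+\ell_j\}$, system \eqref{sys} becomes
\begin{equation}\label{inner}
D_j\eta_j=0,\qquad D_jw_j+\lambda^2\eta_j\{\eta_j,g_j\}+\ve\lambda\{b_j\eta_j,\psi_j\}=0 .
\end{equation}
In terms of $q_j=w_j+\ve\lambda b_j\eta_j$, the second equation is equivalent to
\begin{equation}\label{innerq}
D_jq_j+\lambda^2\eta_j\{\eta_j,g_j\}+\ve\lambda b_j\{\eta_j,\psi_j\}=0 .
\end{equation}

For $\lambda=1$ the swirl terms in \eqref{inner} have size $\ve$, and we need the solution for times $s$ larger than $\ve^{-2}$. Our stability estimate only bounds the growth of errors by $\exp(\ve^\gamma s)$, for a small $\gamma>0$. An approximate solution of any finite order in $\ve$ is then useless.

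The main observation is that the slow motion is finite-dimensional and analytic, even though the cores are compactly supported. We regard the shape of the cores as a holomorphic function of $p$ with values in a space of $C^k$ functions. This allows almost $\ve^{-2}$ successive corrections, each of which halves the error, and the resulting accuracy beats the growth. The iteration follows the method of Neishtadt \cite{Ne}, in the form used by MacKay \cite{Ma} for slow manifolds of ordinary differential equations. It requires that no derivative in $y$ be lost at any step. We achieve this by taking as unknowns a family of material curves, described by their area variable as in the contour dynamics of patches \cite{GHH}, together with a density on each curve.

\subsection{Notation}
The constants $c,C>0$, and those implied by $O(\cdot)$, depend only on $h$, $R$ and the profiles, and on the fixed data in Corollary \ref{cor} and Theorem \ref{thm2}. We always take $\ve$ small, and we write
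\[
L=|\log\ve|,\qquad\delta=\ve^{1-2a},\qquad \cP'=\{p\in\Sigma_{2R}^N:\ |p_j-p_l|\ge\ve^a/2\text{ for }j\ne l\}.
\]
Thus $\ve\lambda$, $\ve\lambda^2$, $\ve L$ and $\ve^{1-a}$ are all at most $\delta$. We set $m_j=m(p_j)$ and $\Lambda f=-\frac1{2\pi}\log|\cdot|*f$.

In Sections \ref{sec3}--\ref{sec5}, $z=\sqrt{2I}\,e^{i\theta}$ is a point of $\R^2$. Radial functions are regarded as functions of $I$, and a prime means $\pa_I$. The mean in $\theta$ is $\langle f\rangle$, and $\Pi f=f-\langle f\rangle$. The operator $\pa_\theta^{-1}$ gives the primitive of $\Pi f$ with zero mean. We fix $I_0>0$ such that all profiles are constant for $I\le2I_0$, and put $\An=\{I_0\le I\le1\}$.

\subsection{Structure of the paper}
Section \ref{sec2} describes the Green's function for complex arguments, and Section \ref{sec3} contains the linear theory of one core. The approximate solution is built in Section \ref{sec4}, and its error is estimated in Section \ref{sec5}. In Section \ref{sec6} we pass to exact solutions. Section \ref{sec7} derives the law of motion and proves Theorem \ref{thm1} and Corollary \ref{cor}. Section \ref{sec8} proves Theorem \ref{thm2}.

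\section{The Green's function in the inner variables}\label{sec2}
The first lemma gives Hadamard's form of the fundamental solution.

\begin{lemma}\label{lemG}
The function $G$ is symmetric, analytic off the diagonal, and a fundamental solution of $-\nabla\cdot(K\nabla\,\cdot)$. Near the diagonal,
\begin{equation}\label{had}
G=-G_0\log Q+G_1,\qquad Q=\mathsf q(x,x')(x-x')\cdot(x-x'),
\end{equation}
where $G_0$, $G_1$ and the symmetric matrix $\mathsf q$ are analytic, with $G_0(p,p)=1/(4\pi m(p))$ and $\mathsf q(p,p)=m(p)^2K(p)^{-1}$. If $h=0$, then
\begin{equation}\label{decay}
|\nabla G(x,x')|\le C|x_1-x_1'|^{-3}
\end{equation}
for complex $x,x'$ with $x_2,x_2'$ close to $[\frac1{2R},2R]$ and $|\operatorname{Re}(x_1-x_1')|\ge\max\{C,2|\operatorname{Im}(x_1-x_1')|\}$.
\end{lemma}

\begin{proof}
For $h=0$, $G$ is the classical stream function of a circular filament. Expanding the square root and using $\int\cos\phi\,\dd\phi=0$ gives \eqref{decay}.

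For $h>0$, the integrand in \eqref{green} equals $(h^2+x\cdot R_\phi x')/(h|\phi|)+O(|\phi|^{-3})$ for large $|\phi|$, uniformly for bounded complex $x,x'$. So the limit exists, and it is symmetric and analytic off the diagonal. Let $\mathbf A$ be the Newtonian potential of the vorticity $w\xi/h$, renormalised in the same way. The first term of $G$ is the kernel of $w\mapsto\mathbf A\cdot\xi/h$, which is a stream function for the projection of $\nabla\times\mathbf A$. By \eqref{twoform} this velocity has constant swirl, and the Biot--Savart integral on the axis shows that the constant is $\frac1{2\pi}\int w$. Again by \eqref{twoform}, the operator $-\nabla\cdot(K\nabla\,\cdot)$ maps the first term of $G$ to $\delta_{x'}-b/2\pi$. It maps the quadratic term to $b/2\pi$.

We turn to \eqref{had}. For $x$ near $x'$, the expression under the square root in \eqref{green} has a nondegenerate minimum near $\phi=0$. The minimum value $Q$ is the squared distance between the two orbits, and has the stated form. By the analytic Morse lemma with parameters, $G$ equals an analytic function plus
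\[
\int_{-u_0}^{u_0}\frac{F(u;x,x')}{\sqrt{Q+u^2}}\,\dd u ,
\]
where $F$ is holomorphic for $|u|\le 2u_0$ and $F(0;p,p)=1/(4\pi m(p))$.

Let $\mathcal D\varphi=(Q+u^2)\pa_u\varphi+u\varphi$, so that $(n+1)u^{n+1}=\mathcal Du^n-nQu^{n-1}$. Applying this identity repeatedly to the Taylor series of $F$ gives $F=G_0+\mathcal D\varphi$, with $G_0$ independent of $u$ and $G_0=F(0)$ when $Q=0$. The series for $G_0$ and $\varphi$ converge uniformly for $|Q|\le u_0^2/2$ and $|u|\le u_0$. Since $\mathcal D\varphi/\sqrt{Q+u^2}=\pa_u(\varphi\sqrt{Q+u^2})$, the integral is $-G_0\log Q$ plus an analytic function.
\end{proof}

Let $\cU$ be the neighbourhood of $\cP'$ in $\C^{2N}$ of radius $c\,\ve^a$, with $c$ small. Set
\[
G_{jl}(y,y')=G(p_j+\ve A_jy,\,p_l+\ve A_ly'),\qquad\psi_j[w](y)=\sum_l\int G_{jl}(y,y')w_l(y')\,\dd y' .
\]

\begin{lemma}\label{lemK}
Let $p\in\cU$ and $y,y'\in\C^2$ with $|y|,|y'|<10$. For $l\ne j$, the function $\nabla_yG_{jl}$ is holomorphic and $O(\delta)$. If $d=y-y'$ satisfies $|\operatorname{Im}d|<\frac12|\operatorname{Re}d|$, then $\nabla_yG_{jj}$ is holomorphic and
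\begin{equation}\label{ker}
\nabla_yG_{jj}=-\frac{d}{2\pi m_j\,d\cdot d}+O\Big(\frac\delta{|d|}\Big).
\end{equation}
Estimate \eqref{ker} holds for $p_j$ in a fixed complex neighbourhood of $\Sigma_{2R}$. Moreover, for $p\in\cP'$ and functions $w_l$ supported in $B_2$,
\begin{equation}\label{schauder}
\big\|\nabla\psi_j[w]-m_j^{-1}\nabla\Lambda w_j\big\|_{C^{2,1/2}(B_3)}\le C\delta\sum_l\|w_l\|_{C^{1,1/2}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $l\neq j$. If the two points are close, then $\operatorname{Re}Q\ge c|p_j-p_l|^2$, so $|\nabla G|\le C\ve^{-a}$. Otherwise $\nabla G$ is bounded. Hence $\nabla_yG_{jl}=O(\ve^{1-a})$.

Let $l=j$. Then $\operatorname{Re}(d\cdot d)\ge c|d|^2$. Since $A_j\mathsf q(p_j,p_j)A_j=m_j\mathrm{Id}$, we have $Q=\ve^2m_j(d\cdot d)(1+O(\ve))$. It follows that $|\log Q|\le CL/|d|$ and $\nabla_y\log Q=2d/(d\cdot d)+O(\ve/|d|)$. Inserting this in \eqref{had} gives \eqref{ker}.

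Finally, let $\varphi=\psi_j[w]-m_j^{-1}\Lambda w_j$. The kernel bounds give $|\nabla\varphi|\le C\delta\sum_l\|w_l\|_\infty$ in $B_4$. There $\varphi$ solves
\[
-\nabla\cdot(K_j\nabla\varphi)=\nabla\cdot\big((m_j^{-1}K_j-\mathrm{Id})\nabla\Lambda w_j\big),
\]
where $K_j=A_j^{-1}K(p_j+\ve A_jy)A_j^{-1}$ equals $m_j\mathrm{Id}+O(\ve)$ in every $C^k(B_4)$. Interior Schauder estimates yield \eqref{schauder}.
\end{proof}

\section{Inner linear theories}\label{sec3}
In this section we drop the index $j$. We assume $W\ge0$, since replacing $W$ by $-W$ only changes the sign of the operators below. The angular velocity of the core,
\[
\Omega(I)=-\pa_I\Lambda W=\frac1{2I}\int_0^IW,
\]
is strictly positive. On functions with $\langle f\rangle=0$ we define
\[
\cT f=\Omega f+\Lambda(W'f),\qquad (f_1,f_2)=\int f_1\bar f_2\,|W'|\,\dd z .
\]
The positivity of $\cT$ is a form of the variational principle of Kelvin and Arnold; see \cite{GS}.

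\begin{lemma}\label{lemT}
The operator $\cT$ is symmetric and nonnegative for $(\cdot,\cdot)$, it vanishes on $z_1$ and $z_2$, and
\begin{equation}\label{coerc}
(f,f)\le C\big[(\cT f,f)+|(f,z_1)|^2+|(f,z_2)|^2\big].
\end{equation}
Moreover, let $\mathcal F=\{f\in C^4(\An):\langle f\rangle=0,\ (f,z_1)=(f,z_2)=0\}$. Then $(f,v)\mapsto-\cT f+v_2z_1-v_1z_2$ is an isomorphism from $\mathcal F\times\C^2$ onto $\{f\in C^4(\An):\langle f\rangle=0\}$.
\end{lemma}

\begin{proof}
Symmetry is clear, and the identity $\pa_i\Lambda W=\Lambda\pa_iW$ says that $\cT z_i=0$. Write $r=|z|$ and $\dd\nu=|W'|\,r\,\dd r$. On the mode $f(r)e^{in\theta}$, the quadratic form is $2\pi$ times
\[
\int\Omega|f|^2\dd\nu-\iint k_n(r,\tilde r)f(r)\overline{f(\tilde r)}\,\dd\nu\,\dd\tilde\nu,\qquad k_n=\frac1{2|n|}\Big(\frac{\min(r,\tilde r)}{\max(r,\tilde r)}\Big)^{|n|}.
\]
The equation $\cT z_1=0$ reads $\Omega r=\int k_1\tilde r\,\dd\tilde\nu$. For $|n|=1$ the above expression is therefore
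\[
\frac12\iint k_1\,r\tilde r\,\Big|\frac{f(r)}r-\frac{f(\tilde r)}{\tilde r}\Big|^2\dd\nu\,\dd\tilde\nu .
\]
For $|n|\ge2$ we have $k_n\le k_1/2$. Applying the case $n=1$ to $|f|$, we find that the expression is at least $\frac12\int\Omega|f|^2\dd\nu$.

Thus $\cT\ge0$, and its kernel in the weighted $L^2$ space is spanned by $z_1,z_2$. The same holds in $C^4(\An)$, because $\cT f=0$ determines $f$ from $W'f$. In both spaces $\cT$ is a compact perturbation of the invertible operator $\Omega$. This gives \eqref{coerc}, and shows that the range in $C^4(\An)$ has codimension two. By symmetry the range is orthogonal to $z_1$ and $z_2$, so these functions span a complement.
\end{proof}

\begin{lemma}\label{lemgroup}
The equation $\pa_s\zeta+\Omega\,\pa_\theta\zeta+W'\pa_\theta\Lambda\zeta=0$ generates a group on $L^2(B_2)$ of norm at most $C(1+|s|)$.
\end{lemma}

\begin{proof}
The generator is a bounded perturbation of a skew-adjoint operator. It preserves Fourier modes, which justifies the computations below. Write $\zeta=\zeta_1-W'f$, where $\zeta_1$ is the datum transported by $\Omega\,\pa_\theta$, and
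\[
\pa_sf+\pa_\theta\cT f=\pa_\theta\Lambda\zeta_1,\qquad f(0)=0 .
\]
The right-hand side has weighted norm at most $C\|\zeta(0)\|_{L^2}$. Since $\cT$ is bounded and nonnegative,
\[
\Big|\frac{\dd}{\dd s}(\cT f,f)\Big|\le 2|(\cT f,\pa_\theta\Lambda\zeta_1)|\le C(\cT f,f)^{1/2}\|\zeta(0)\|_{L^2}.
\]
Since $\cT\pa_\theta z_i=0$, we also have $|\frac{\dd}{\dd s}(f,z_i)|\le C\|\zeta(0)\|_{L^2}$. We conclude by \eqref{coerc}.
\end{proof}

\section{Construction of the approximate solution}\label{sec4}
\subsection{The ansatz}
For each core the unknowns are a deformation $f\in\mathcal F$, a density $\sigma\in C^3(\An)$ and the velocity $v\in\C^2$ of the frame \eqref{frame}. We collect them in $Z=(f_j,\sigma_j,v_j)_{j=1}^N$, with the product norm $\|Z\|$, and omit the index $j$ where possible.

We extend $f$ to a $C^4$ function supported in $\{I_0/2<I<3/2\}$, using a fixed bounded linear operator acting in the variable $I$ only. Set
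\[
F=I+f,\qquad Y(z)=z\sqrt{F/I},\qquad X=p+\ve AY .
\]
For small real $f$, the map $Y$ is a $C^4$ diffeomorphism of $\R^2$ with Jacobian $F_I$. We look for the inner solution in the form
\begin{equation}\label{ansatz}
\eta^a\circ Y=S,\qquad q^a\circ Y=W+\frac{S'\sigma}{F_I},\qquad w^a=q^a-\ve\lambda b_j\eta^a .
\end{equation}
Let $\Psi=\psi_j[w^a]\circ Y$. A change of variables gives
\begin{equation}\label{gradPsi}
\begin{gathered}
\nabla\Psi_j(z)=DY_j(z)^T\sum_l\int\nabla_yG_{jl}\big(Y_j(z),Y_l(z')\big)\varpi_l(z')\,\dd z',\\
\varpi=\big(W-\ve\lambda S\,b(X)\big)F_I+S'\sigma .
\end{gathered}
\end{equation}
This formula does not involve $Y^{-1}$, and we use it to define $\nabla\Psi$ for complex $p$ and $Z$. We also put
\[
\Phi=\Psi+\ell\circ Y,\qquad\widetilde\Omega=-\frac{\Phi_I}{F_I},\qquad B(I)=\int_0^I\langle b(X)F_I\rangle\,\dd I' .
\]
We shall see in Section \ref{sec5} that \eqref{ansatz} solves \eqref{inner} if the following two quantities vanish on $\An$:
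\begin{equation}\label{E12}
\begin{aligned}
E_1&=\pa_sf-\pa_\theta\Phi,\\
E_2&=\pa_s\sigma+\pa_\theta\big(\widetilde\Omega\sigma+\lambda^2S\,g(X)\big)+\ve\lambda\,b(X)\,\pa_\theta\Psi .
\end{aligned}
\end{equation}
We integrate these equations in $\theta$, and replace the mean of the second by the conservation law $\langle\sigma\rangle=-\ve\lambda B$. This leads to the map $\cN(p,Z)$ whose components, for each core, are
\begin{equation}\label{defN}
\begin{aligned}
\cN_1&=\Pi\Phi,\\
\cN_2&=\Pi\big(\widetilde\Omega\sigma+\lambda^2S\,g(X)\big)+\ve\lambda\,\pa_\theta^{-1}\big(b(X)\pa_\theta\Psi\big)+\langle\sigma\rangle+\ve\lambda B .
\end{aligned}
\end{equation}
Only $\nabla\Psi$ enters, since $\Pi\Phi=\pa_\theta^{-1}\pa_\theta\Phi$. We measure $\cN_1$ in $C^4(\An)$, where it has zero mean, and $\cN_2$ in $C^3(\An)$. The problem to solve is
\begin{equation}\label{prob}
\cN(p,Z)=\mathcal J\pa_sZ,\qquad \mathcal J(f,\sigma,v)=\big(\pa_\theta^{-1}f,\,-\pa_\theta^{-1}\sigma\big).
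\end{equation}

\subsection{The problem with a given right-hand side}

\begin{prop}\label{propS}
For $p\in\cU$ and $\|\Upsilon\|\le c$, the equation $\cN(p,Z)=\Upsilon$ has a unique solution $Z=\mathcal S(p,\Upsilon)$ in a fixed small ball around $0$. The map $\mathcal S$ is holomorphic, is real for real arguments, and satisfies
\[
\|\mathcal S(p,0)\|\le C\delta,\qquad\|\mathcal S(p,\Upsilon)-\mathcal S(p,\Upsilon')\|\le C\|\Upsilon-\Upsilon'\| .
\]
\end{prop}

\begin{proof}
We first show that $\nabla\Psi_j$ is a bounded holomorphic function of $(p,Z)$ with values in $C^3(\An)$, for $Z$ in a fixed ball. By Lemma \ref{lemK}, the terms $l\ne j$ in \eqref{gradPsi} are holomorphic and $O(\delta)$.

In the term $l=j$ we substitute $z'=z-\zeta$, where $|\zeta|\le3$, and write
\[
Y(z-\zeta)=Y(z)-|\zeta|\,e_\zeta(z),\qquad e_\zeta(z)=\int_0^1DY(z-t\zeta)\frac\zeta{|\zeta|}\,\dd t .
\]
Then $\|e_\zeta-\zeta/|\zeta|\,\|_{C^3}\le C\|f\|_{C^4}$, uniformly in $\zeta$. By \eqref{ker},
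\[
|\zeta|\,(\nabla_yG_{jj})(y,y-|\zeta|e)=-\frac{e}{2\pi m_j\,e\cdot e}+O(\delta).
\]
This function of $(y,e)$ is holomorphic on a fixed complex neighbourhood of $\overline{B_2}\times\mathbb S^1$. Substitution into a bounded holomorphic function is a bounded holomorphic operation on the algebra $C^3(\An)$. Also $\varpi(\cdot-\zeta)$ is bounded in $C^3$. Hence the integrand is holomorphic in $(p,Z)$, with $C^3$ norm at most $C/|\zeta|$, which is integrable. This proves the claim.

The argument also shows that $\cN=\cN^0+O(\delta)$ on a fixed ball. Here $\cN^0$ is obtained by replacing $G_{jj}$ with $-\frac1{2\pi m_j}\log|y-y'|$, and dropping the interactions and all terms with a factor $\ve$ or $\lambda$. We used that $\lambda^2\Pi g(X)=O(\ve\lambda^2)$.

By radial symmetry, $\cN^0(p,0)=0$. At $Z=0$, the first variations of $W\circ Y^{-1}$ and of $(\Lambda W)\circ Y$ are $-W'f$ and $-\Omega f$. Hence, for each core,
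\[
D_Z\cN^0(p,0)[f,\sigma,v]=\Big(\frac{-\cT f+\Pi\Lambda(S'\sigma)}{m}+v_2z_1-v_1z_2,\ \ \frac\Omega m\,\Pi\sigma+\langle\sigma\rangle\Big).
\]
This operator is triangular, and by Lemma \ref{lemT} its inverse is bounded uniformly in $p$. Cauchy's estimates give $D_Z\cN(p,Z)-D_Z\cN^0(p,0)=O(\delta+\|Z\|)$ on a smaller ball. The contraction principle completes the proof.
\end{proof}

\subsection{The iteration}
Applying Proposition \ref{propS} to each core alone, with $\Upsilon=0$, we obtain a first approximation $Z_0(p)$. Its $j$-th component depends only on $p_j$ and is holomorphic in a fixed neighbourhood of $\Sigma_{2R}$. Hence $\|Z_0\|+\|DZ_0\|\le C\delta$. Guided by \eqref{frame} and \eqref{prob}, we define recursively
\begin{equation}\label{iter}
V_n=(\ve A_jv_{n,j})_{j=1}^N,\qquad \dot Z_n=DZ_n[V_n],\qquad Z_{n+1}=\mathcal S(p,\mathcal J\dot Z_n).
\end{equation}
In particular $\|\dot Z_0\|+\|Z_1\|\le C\delta$. We state the next result for a general norm, as this will be needed in Section \ref{sec8}.

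\begin{prop}\label{propiter}
Let $|\cdot|_*\le|\cdot|$ be a norm on $\C^{2N}$, let $\mathcal Q\subset\cP'$, and let $\mathcal Q_r$ be its complex $r$-neighbourhood in this norm. Suppose that Proposition \ref{propS} and the above bounds for $Z_0$ hold on $\mathcal Q_r$. Put $d_0=\sup_{\mathcal Q_r}\|Z_1-Z_0\|$, and let $\nu>0$ satisfy
\[
\ve d_0+\sup_{\mathcal Q_r}|V_0|_*\le\nu .
\]
Then for $1\le n\le c\,r/\nu$ the functions $Z_n$ are defined near $\mathcal Q$, and on $\mathcal Q$
\begin{equation}\label{geom}
\|Z_n-Z_0\|\le2d_0\le C\delta,\qquad\|Z_{n+1}-Z_n\|+\|\dot Z_n-\dot Z_{n-1}\|\le2^{-n}.
\end{equation}
\end{prop}

\begin{proof}
Let $\Delta=C_1\nu$, with $C_1$ large. We show by induction that, as long as $n\Delta<r$, the function $Z_{n+1}$ is holomorphic on $\mathcal Q_{r-n\Delta}$ and satisfies there
\[
d_n:=\sup\|Z_{n+1}-Z_n\|\le2^{-n}d_0,\qquad \|\dot Z_n-\dot Z_{n-1}\|\le d_{n-1}.
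\]
Assume this for smaller indices. On $\mathcal Q_{r-(n-1)\Delta}$ we then have $\|Z_k-Z_0\|\le2d_0$ for $k\le n$. Therefore $|V_n|_*\le C\nu$ and $|V_n-V_{n-1}|\le C\ve d_{n-1}$. Write
\[
\dot Z_n-\dot Z_{n-1}=D(Z_n-Z_{n-1})[V_n]+D(Z_{n-1}-Z_0)[V_n-V_{n-1}]+DZ_0[V_n-V_{n-1}] .
\]
Applying Cauchy's estimate to the first two terms, we obtain on $\mathcal Q_{r-n\Delta}$
\[
\|\dot Z_n-\dot Z_{n-1}\|\le C\Big(\frac\nu\Delta+\frac{\ve d_0}\Delta+\ve\delta\Big)d_{n-1}\le C\Big(\frac2{C_1}+\ve\delta\Big)d_{n-1}.
\]
For large $C_1$ this is at most $d_{n-1}$. So $\|\dot Z_n\|\le C\delta$, and $Z_{n+1}$ is defined. After increasing $C_1$, the Lipschitz bound for $\mathcal S$ gives $d_n\le d_{n-1}/2$. All constants are independent of $n$, and \eqref{geom} follows since $d_0\le C\delta$.
\end{proof}

We apply this with the Euclidean norm, $\mathcal Q=\cP'$, $r=c\,\ve^a$ and $\nu=C\ve\delta$. Thus \eqref{geom} holds on $\cP'$ for
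\begin{equation}\label{nstar}
n\le n_*:=\lfloor c\,\ve^{-2+3a}\rfloor .
\end{equation}

\section{Error of approximation}\label{sec5}
For a collection of functions $(w_j,\eta_j)$ supported in $B_2$, we write
\[
\|(w,\eta)\|_{\mathcal X}=\sum_j\big(\|w_j\|_{C^{1,1/2}}+\|\eta_j\|_{C^{2,1/2}}\big).
\]

\begin{prop}\label{properr}
Let $p(s)\in\cP'$ solve $\dd p/\dd s=V_n(p)$, and suppose that \eqref{geom} holds along this curve. Define $(w^a,\eta^a)$ by \eqref{ansatz} with $Z=Z_n(p(s))$. Then
\[
\|w_j^a-W_j\|_{C^3}+\|\eta_j^a-S_j\|_{C^4}\le C\delta,
\]
and $(w^a,\eta^a)$ solves \eqref{inner} up to an error of $\mathcal X$ norm at most $C2^{-n}$. Moreover, let $J=I\circ Y^{-1}$, and let $D^a$ be the material derivative $D_j$ of the approximate solution. Then $|D^aJ|\le C2^{-n}$ on $Y(\An)$.
\end{prop}

\begin{proof}
The first bound follows from $\|Z_n\|\le C\delta$. Outside $Y(\An)$ the functions $\eta^a$ and $q^a$ are locally constant in $(y,s)$, so the equations hold there exactly.

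On $\An$ we compute the motion of a fluid particle in the labels $(I,\theta)$. Let $\varphi=\psi_j+\ell_j$. In the coordinates $F=|y|^2/2$ and $\theta$, the particle satisfies $\dot F=\pa_\theta\varphi$ and $\dot\theta=-\pa_F\varphi$. Since $\Phi=\varphi\circ Y$, this gives
\[
\dot\theta=\widetilde\Omega,\qquad \dot I=-E_1/F_I .
\]
Hence $D^aJ=-E_1/F_I$ and $D^a\eta^a=-S'E_1/F_I$, where we omit the composition with $Y$.

Differentiating the definition of $E_1$ in $I$ gives $\pa_sF_I+\pa_\theta(\widetilde\Omega F_I)=\pa_IE_1$. Also, $F_I\{\eta^a,k\}=S'\pa_\theta(k\circ Y)$ for any function $k$. Using these two identities, we find that the left-hand side of \eqref{innerq} equals
\[
\frac1{F_I}\Big[S'E_2-W'E_1-\pa_I\Big(\frac{S'\sigma E_1}{F_I}\Big)\Big].
\]
It therefore suffices to prove that $\|E_1\|_{C^4}+\|E_2\|_{C^3}\le C2^{-n}$.

We have $\pa_sZ=\dot Z_n$ and $\cN(p,Z_n)=\mathcal J\dot Z_{n-1}$. Differentiating the latter identity in $\theta$, and also taking its mean, we get
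\[
E_1=\dot f_n-\dot f_{n-1},\qquad \Pi E_2=\Pi(\dot\sigma_n-\dot\sigma_{n-1}),\qquad\langle\sigma\rangle=-\ve\lambda B .
\]
It remains to compute $\langle E_2\rangle$. The number $2\pi\ve^2B(I)$ is the integral of $b$ over the region enclosed by the curve $X(I,\cdot)$. The rate at which this curve sweeps area is given by
\[
\ve^{-2}\,\pa_sX\wedge\pa_\theta X=\pa_sF-\pa_\theta(\ell\circ Y)=\pa_\theta\Psi+E_1 .
\]
Thus $\pa_sB=\langle b(X)(\pa_\theta\Psi+E_1)\rangle$, and so $\langle E_2\rangle=-\ve\lambda\langle b(X)E_1\rangle$. The result now follows from \eqref{geom}.
\end{proof}

\section{From approximate to exact solutions}\label{sec6}
For functions supported in a fixed compact subset of $\Sigma$, the map $w\mapsto\nabla\psi$ gains one derivative locally in H\"older spaces. The usual theory of transport equations therefore applies to \eqref{sys}. The system is locally well posed for compactly supported data in $C^{k,1/2}\times C^{k+1,1/2}$, $k\ge1$. A solution continues, and keeps its regularity, as long as its $C^{1,1/2}\times C^{2,1/2}$ norm stays bounded and its support stays in a compact subset of $\Sigma$.

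\begin{prop}\label{propstab}
Let $(p,w^a,\eta^a)$ be as in Proposition \ref{properr}, with $n\ge n_*$, on an interval of $s$ of length at most $\ve^{-2-a}$. At one endpoint take data for \eqref{inner} which are supported in $\{J\le J_0\}$, with $\frac12\le J_0\le\frac9{10}$. Suppose that their $\mathcal X$ distance from $(w^a,\eta^a)$ is $\rho_0\le2^{-n_*/2}$, and put $\rho=\rho_0+2^{-n}$. Then the solution exists on the whole interval, is supported in $\{J\le J_0+2^{n_*/3}\rho\}$, and satisfies
\[
\|(w-w^a,\eta-\eta^a)\|_{\mathcal X}\le2^{n_*/4}\rho .
\]
\end{prop}

\begin{proof}
Let $(\zeta,\vartheta)=(w-w^a,\eta-\eta^a)$. By a continuity argument, we may assume that the solution is supported in $B_2$ and that $\|(\zeta,\vartheta)\|_{\mathcal X}\le\delta$. By \eqref{schauder}, the velocity $U_j=\nabla^\perp(\psi_j[w]+\ell_j)$ then differs from the rotation field $m_j^{-1}\Omega_j\pa_\theta$ by $O(\delta)$ in $C^{2,1/2}(B_3)$. Subtracting the equations, and using \eqref{schauder}, Proposition \ref{properr} and $\nabla g_j=O(\ve)$, we get
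\begin{equation}\label{diff}
\begin{aligned}
\pa_s\vartheta_j+U_j\cdot\nabla\vartheta_j&=-\{\eta_j^a,\psi_j[\zeta]\}+O(2^{-n})&&\text{in }C^{2,1/2},\\
\pa_s\zeta_j+U_j\cdot\nabla\zeta_j&=-m_j^{-1}W_j'\pa_\theta\Lambda\zeta_j+O\big(\delta\|(\zeta,\vartheta)\|_{\mathcal X}+2^{-n}\big)&&\text{in }C^{1,1/2}.
\end{aligned}
\end{equation}
We divide the interval into pieces of length at most $T_*=\ve^{-1/20}$.

\smallskip
\noindent\textbf{Step 1: transport on one piece.} The flow $\Theta$ of $m_j^{-1}\Omega_j\pa_\theta$ is a differential rotation. The derivatives of order $k$ of $\Theta^{\pm1}$ are therefore $O(T_*^k)$. Let $U'$ be the rest of $U_j$, multiplied by a cut-off which equals $1$ on $B_2$ and is supported in $B_3$. The full flow is $\Theta\circ\Xi$, where $\Xi$ is the flow of $(D\Theta)^{-1}U'\circ\Theta$. This field is $O(T_*^7\delta)$ in $C^{2,1/2}$. Since $T_*^8\delta\le1$, the maps $\Xi^{\pm1}-\mathrm{id}$ are bounded in $C^{2,1/2}$. So transport between any two times of one piece has norm at most $CT_*^3$ on $C^{1,1/2}$ and on $C^{2,1/2}$.

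\smallskip
\noindent\textbf{Step 2: growth on one piece.} Let $\mathsf d$ be the value of $\|(\zeta,\vartheta)\|_{\mathcal X}+2^{-n}$ at the start of the piece. Let $\mathsf M$, $\mathsf M_1$ and $\mathsf M_0$ be the suprema on the piece of $\|(\zeta,\vartheta)\|_{\mathcal X}$, $\sum_j\|\zeta_j\|_{C^{1,1/2}}$ and $\sum_j\|\zeta_j\|_{L^2}$.

The term $U'\cdot\nabla\zeta_j$ is $O(\delta\mathsf M)$ in $L^2$. We remove the factor $m_j^{-1}$ by a change of time, and apply Lemma \ref{lemgroup} and Duhamel's formula. This gives
\[
\mathsf M_0\le CT_*^2(\mathsf d+\delta\mathsf M).
\]
Next, Schauder estimates and interpolation give
\[
\|W_j'\pa_\theta\Lambda\zeta_j\|_{C^{1,1/2}}\le C\|\zeta_j\|_{C^{0,1/2}}\le C\,\mathsf M_0^{2/5}\mathsf M_1^{3/5}.
\]
Step 1 and \eqref{diff} therefore yield
\[
\mathsf M_1\le CT_*^4\big(\mathsf d+\delta\mathsf M+\mathsf M_0^{2/5}\mathsf M_1^{3/5}\big),\qquad \mathsf M\le CT_*^4(\mathsf d+\mathsf M_1).
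\]
By Young's inequality, $\mathsf M_1\le CT_*^4(\mathsf d+\delta\mathsf M)+CT_*^{10}\mathsf M_0$. Altogether, $\mathsf M\le CT_*^{16}(\mathsf d+\delta\mathsf M)$. Since $T_*^{16}=\ve^{-4/5}$, the last term can be absorbed, and $\mathsf M\le\ve^{-1}\mathsf d$.

\smallskip
\noindent\textbf{Step 3: conclusion.} Each piece multiplies $\mathsf d$ by at most $2/\ve$, and there are at most $1+\ve^{-2-a+1/20}$ pieces. The logarithm of the total factor is thus $O(L\,\ve^{-1.96})$, whereas $n_*\ge c\,\ve^{-1.97}$. This proves the stated bound, which is much smaller than $\delta$.

The union of the supports of $w_j$ and $\eta_j$ is carried by the flow. Along a trajectory in $Y(\An)$ we have $|D_jJ|\le|D^aJ|+C|\nabla\psi_j[\zeta]|\le C2^{n_*/4}\rho$. Integrating in time gives the bound on the support, which therefore stays in $B_{3/2}$. This closes the continuity argument.
\end{proof}

\section{The reduced problem}\label{sec7}

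\begin{lemma}\label{lemlaw}
Consider a classical solution of \eqref{inner} supported in $B_2$, with $p\in\cP'$ and $|w_j-W_j|+|\eta_j-S_j|\le C\delta$. Let $P_j(t)$ be the centre of mass of $w$ over the $j$-th core. Then
\[
|P_j-p_j|\le C\ve\delta,\qquad \Gamma_j\dot P_j=\nabla_{P_j}^\perp H(P)+O(\ve^{1-4a}).
\]
\end{lemma}

\begin{proof}
The first bound holds because $W_j$ is radial. Let $\int_j$ denote the integral in $x$ over the $j$-th core. By \eqref{sys}, the mass $\int_jw=\Gamma_j+O(\delta)$ is constant, and
\[
\frac{\dd}{\dd t}\int_jx\,w=\int_jw\,\nabla^\perp\psi+\int_jb\eta\,\nabla^\perp\psi+\frac12\int_j\eta^2\,\nabla^\perp g .
\]
The last term is $\frac12\lambda^2M_j\nabla^\perp g(p_j)+O(\lambda^2\delta)$. The second term is $O(\lambda\delta)$, by Lemma \ref{lemK} and because $\int S_j\nabla^\perp\Lambda W_j=0$. In the first term, each core $l\neq j$ contributes $\Gamma_j\Gamma_l\nabla_x^\perp G(p_j,p_l)+O(\delta\ve^{-a})$.

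Since $G$ is symmetric, the $j$-th core itself contributes
\[
\frac12\int_j\int_jw(x)w(x')\,(\nabla_x+\nabla_{x'})^\perp G .
\]
Let $\pa$ be a component of $\nabla_x+\nabla_{x'}$. It annihilates $x-x'$. With $d=y-y'$, \eqref{had} gives
\[
\pa G=-\pa G_0\,\log(\ve^2m_j|d|^2)-G_0\,\frac{(\pa\mathsf q)A_jd\cdot A_jd}{m_j|d|^2}+\pa G_1+O\big(\ve L+\ve|\log|d||\big),
\]
where the coefficients are evaluated at $(p_j,p_j)$. We may thus replace $w_j$ by $W_j$, with an error $O(\delta L)$.

Since $W_j$ is radial, the quotient may then be replaced by its mean over the direction of $d$. This mean is $\frac12\operatorname{tr}(\mathsf q^{-1}\pa\mathsf q)=\pa\log m$. Noting that $\mathcal R=G_1-G_0\log m$ on the diagonal, we find that the contribution is
\[
\nabla^\perp\Big[\frac{\Gamma_j^2(L+e_j)}{4\pi m}+\frac{\Gamma_j^2}2\mathcal R\Big](p_j)+O(\delta L).
\]
Finally, the first and second derivatives of $H$ are $O(\ve^{-2a})$ near $\cP'$. So we may replace $p$ by $P$, and the mass by $\Gamma_j$, within the stated error.
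\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Solve $\dd p/\dd s=V_{n_*}(p)$ with $p(0)=P^0$. Let $T_\ve$ be the first time $t$ at which $p$ reaches $\pa\cP'$, or $\ve^{-a}$ if this is smaller. By mollification, choose $C^\infty$ data supported in $\{J\le\frac35\}$ and within $2^{-n_*}$ of $(w^a,\eta^a)$ in $\mathcal X$. Proposition \ref{propstab} gives a smooth solution on $[0,T_\ve]$.

This solution is supported in $B_{3/2}$ and stays within $C\delta$ of $(W_j,S_j)$ in $\mathcal X$. Lemma \ref{lemlaw} gives (ii). It also gives (iii), since the distance from $\cP$ to $\pa\cP'$ is much larger than $\ve\delta$. Replacing $p_j$ by $P_j$ in \eqref{frame} changes $y$ by an affine map within $O(\delta)$ of the identity, and (i) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) An orbit of radius $r$ has $\kappa\mathbf B=r|\xi|^{-3}(r\,\mathbf e_3-h\,\mathbf e_\theta)$. The projection of this vector is $\nabla^\perp(1/m)$. Also $\nabla g=-2mg\,\nabla(1/m)$. As long as the points stay apart, \eqref{law} therefore reads
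\[
\frac{\dd P_j}{\dd\tau}=c_j(P_j)\,\nabla^\perp\Big(\frac1m\Big)(P_j)+o(1).
\]
The limit equation is \eqref{binormal}, and it preserves the radii. By Gronwall's lemma, the points stay apart and converge on bounded intervals of $\tau$. In \eqref{twoform}, $q$ converges to the corresponding sum of Dirac masses, while $\|\eta\|_{L^1}=O(\ve\lambda)\to0$. This proves (i).

(ii) Near the origin, $\nabla^\perp(1/m)=-ih^{-2}x+O(|x|^3)$ in complex notation. Moreover $G_0(0,0)=1/4\pi$ and $\mathsf q(0,0)=\mathrm{Id}$. By \eqref{law} and \eqref{had}, the points $\tilde\zeta_j=L^{1/2}P_j$ satisfy
\[
\frac{\dd\tilde\zeta_j}{\dd\tau}=-\frac{ic_j(0)}{h^2}\tilde\zeta_j+\frac i{2\pi}\sum_{l\ne j}\Gamma_l\frac{\tilde\zeta_j-\tilde\zeta_l}{|\tilde\zeta_j-\tilde\zeta_l|^2}+o(1)
\]
as long as they are bounded and separated. Without the error term this is the system solved by $\zeta_j$, and Gronwall's lemma applies.

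(iii) Here $H=\mathcal E(P_{1,2})+\mathcal E(P_{2,2})+\Gamma^2G(P_1,P_2)$, where $\mathcal E(x_2)=\frac{\Gamma^2L}{4\pi}\sqrt{2x_2}+O(1)$ in $C^2$. Hence $cL\le-\mathcal E''\le CL$. By \eqref{law}, both $H$ and $P_{1,2}+P_{2,2}$ vary by at most $\ve^{4/5}$ on $[0,T_\ve]$.

Let $d=P_1-P_2$. As long as $|d|\le L^{-1/4}$, these two conservation laws and \eqref{had} give
\[
\Theta\,Ld_2^2+2\Gamma^2G_0(p_*,p_*)\log\big(L^{1/2}|d|\big)=O(1),\qquad\text{with }c\le\Theta(t)\le C .
\]
Since the first term is nonnegative, $L^{1/2}|d|\le C$. Then the first term is bounded, and so $L^{1/2}|d|\ge c$. It follows that $P$ stays in $\cP$, and $T_\ve=\ve^{-a}$. Moreover,
\[
\Gamma\,d\wedge\dot d=-d_2\big(\mathcal E'(P_{1,2})-\mathcal E'(P_{2,2})\big)-\Gamma^2d\cdot(\nabla_x-\nabla_{x'})G+o(1)\ge4\Gamma^2G_0(p_*,p_*)+o(1).
\]
So $d$ turns around the origin with angular velocity at least $cL$. In each full turn, each ring passes through the other.
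\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec8}
As the rings separate, the domain of analyticity in $p$ grows and more corrections become possible. The accuracy then improves faster than errors can grow, which lets us solve backwards from $t=\infty$. We fix $R$ such that the points $P^0_j$ lie in the interior of $\Sigma_R$.

\smallskip
\noindent\textbf{Step 1: one ring.} For a single core with $h=0$, the map $\cN$ does not depend on the height $p_1$. It also commutes with the reflection $z_1\mapsto-z_1$, combined with $(v_1,v_2)\mapsto(v_1,-v_2)$. By uniqueness, $Z_0$ has $v_2=0$. Since $A$ is diagonal, $V_0$ has no radial component, and $\dot Z_0=0$.

By the computation in Section \ref{sec5}, each component of $Z_0$ is therefore an exact travelling ring. By Lemma \ref{lemlaw}, its speed at a point $p_j$ of radius $r$ is $L\,(c_j(p_j)/r+o(1))$.

\smallskip
\noindent\textbf{Step 2: distant rings.} For large $D$, let
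\[
\mathcal Q^D=\{p\in\Sigma_{2R}^N:\ |p_{j,1}-p_{l,1}|\ge D\text{ for }j\ne l\},\qquad |p|_*=\max_j\max\Big\{\frac{|p_{j,1}|}D,\,|p_{j,2}|\Big\}.
\]
The map $\cN$ depends on the heights only through their differences. By \eqref{decay}, the interaction kernels are holomorphic and $O(\ve D^{-3})$ on $\mathcal Q^D_r$, for a small $r$ independent of $D$ and $\ve$. Hence Proposition \ref{propS} holds there, and $\cN(p,Z_0)=O(\ve D^{-3})$.

Since $\dot Z_0=0$, we get $d_0\le C\ve D^{-3}$. By Step 1, $|V_0|_*\le C\ve\delta/D$. Proposition \ref{propiter} with $\nu=C\ve\delta/D$ now shows that \eqref{geom} holds on $\mathcal Q^D$ for $n\le cD\ve^{-2+2a}$, and that
\begin{equation}\label{far}
\|Z_n-Z_0\|\le C\ve D^{-3}.
\end{equation}
The recursion \eqref{iter} is local in $p$, so these functions $Z_n$ agree with the earlier ones wherever both are defined.

\smallskip
\noindent\textbf{Step 3: the trajectory.} Let $p(0)=P^0$. For $t\in[i,i+1]$, $i=0,1,\dots$, we solve $\dd p/\dd s=V_{n_i}(p)$ with $n_i=(i+1)n_*$.

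On $[0,1]$ this is the curve used for Theorem \ref{thm1}, so it is within $C\ve\delta$ of a curve satisfying \eqref{law}. As long as the radii stay close to the $r_j$, the difference of any two heights is monotone, with speed at least $cL$. The radial velocities are bounded by
\[
C\sum_{l\ne j}(1+|z_j(t)-z_l(t)|)^{-3}+C\ve^{9/10}.
\]
Hence the radii change by $O(1/L)$. At $t=1$ the heights differ by at least $2c_0L$, for some $c_0>0$.

Let $i\ge1$ and $D_i=c_0Li$. Then $n_i\le cD_i\ve^{-2+2a}$, so Step 2 applies while $p\in\mathcal Q^{D_i}$. By \eqref{far}, $\dd p_j/\dd t$ differs from the velocity of the isolated ring by $O(D_i^{-3})$. These errors are summable. By induction, for $c_0$ small, the curve $p$ is defined for all $t$, the radii stay within $O(1/L)$ of the $r_j$, and the heights differ by at least $2c_0Lt$ for $t\ge1$.

For fixed $\ve$, the radii converge at the rate $O(t^{-2})$. So $p_j(t)$ approaches the uniform motion of a travelling ring from Step 1.

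\smallskip
\noindent\textbf{Step 4: the exact solution.} On $[i,i+1]$ we use the approximate solution given by $Z_{n_i}$. Its error is $O(2^{-n_i})$. By \eqref{geom}, its jump in $\mathcal X$ at $t=i+1$ is also $O(2^{-n_i})$, and so is the jump of $J$.

Fix an integer $k$, and solve \eqref{inner} backwards from $t=k$, with data equal to the approximate solution. Let $\rho_i$ be the largest $\mathcal X$ distance between the exact and approximate solutions on $[i,i+1]$, with $\rho_k=0$. Proposition \ref{propstab} gives
\[
\rho_i\le2^{n_*/4}\big(\rho_{i+1}+C2^{-(i+1)n_*}\big).
\]
By backward induction, $\rho_i\le2^{-(i+1)n_*/2}$. The increments of the bound for $J$ on the support have total sum $o(1)$. Thus the hypotheses of Proposition \ref{propstab} hold at every step, and the solution exists on $[0,k]$.

These bounds do not depend on $k$. By the Arzel\`a--Ascoli theorem, a subsequence converges as $k\to\infty$ to a solution on $[0,\infty)$ with the same bounds. Its velocity is of class $C^2$ in space. It has finite energy, being the Biot--Savart field of a bounded, compactly supported vorticity.

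Properties (i) and (ii) follow from Lemma \ref{lemlaw} as before. The estimates for $r_j(t)$ and $\dot z_j(t)$ follow from Step 3 and \eqref{law}. Finally, $\rho_i\to0$, \eqref{far} and Step 3 give the convergence to a sum of travelling rings. \qed

\end{document}
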